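\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,array}
\title[Coherent cohomology of stacks of stable maps]{Coherent cohomology of
stacks of stable maps in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Oo}{\mathcal O}
\newcommand{\mc}{\mathcal}
\newcommand{\cmod}{\overline{\mathcal M}}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\ev}{ev}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{subsection}

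\begin{document}

\begin{abstract}
We bound the coherent cohomology of descendent insertions on the derived stack
of genus $g$ stable maps to a projective scheme. As a representation of the
group permuting the marked points, it has a number of generators which is at
most exponential in the degree and the number of points, at a rate independent
of $g$. It follows that Givental's permutation-equivariant $K$-theoretic
potentials of a smooth projective variety converge in all genera on a common
domain.
\end{abstract}

\maketitle

\section{Introduction}
The $K$-theoretic Gromov-Witten invariants of a smooth complex projective
variety $X$ are the Euler characteristics of the graded vector spaces
\begin{equation*}
 \mc H = H^\ast\Big(\cmod_{g,n}(X,d),\ \bigotimes_{i=1}^n
 L_i^{k_i}\otimes \ev_i^\ast E_i\Big).
\end{equation*}
Here $\cmod_{g,n}(X,d)$ is the derived stack of stable maps of degree $d$, the
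$L_i$ are the cotangent lines, and the $E_i$ are vector bundles on $X$, which
we take from a fixed finite set. If $G\subset S_n$ preserves the insertions
$(E_i,k_i)$, then $G$ acts on $\mc H$. In this paper we show that, for every
$\varepsilon>0$, the representation $\mc H$ is contained in a free
$\C[G]$-module of dimension at most
\begin{equation}
\label{intro bound}
 c_g\, n!\, C^{d+n}\, e^{\varepsilon \sum |k_i|}.
\end{equation}
The constant $C$ is independent of the genus, and the exponents $k_i$ may have
either sign. There is a version for singular $X$, where $\mc H$ may be
unbounded below.

The statement concerns every cohomology group, and not only the alternating
sum. It also controls the action of $G$. For instance, when all the insertions
are equal, the space of $S_n$-invariants obeys (\ref{intro bound}) with the
factor $n!$ removed. This is what is needed for Givental's
permutation-equivariant theory \cite{givental7}, whose generating series count
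invariants and have no factorials in their denominators. A bound on
$\dim \mc H$ alone would not give their convergence, since this dimension does
grow factorially. We prove that these series converge for every $X$ and every
$g$.

Here is an outline of the argument. Embed $X$ in $\PP^r$. In general $X$ is not
a complete intersection, but $\Oo_X$ always has an infinite resolution by a
free differential graded algebra, with an exponentially bounded number of
generators in each degree. This resolution passes to stacks of maps. Because we
are estimating individual cohomology groups, only its first $O(d+n+g)$ terms
matter. Each of these terms is a tautological complex on
$\cmod_{g,n}(\PP^r,d)$, and is equivariant for the torus of $\PP^r$, although
the differentials are not. A Morse inequality then moves the problem to the
fixed loci, which are products of stacks of stable curves.

What remains, and takes up half of the paper, is the case where $X$ is a point.
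We need the cohomology of $\bigotimes L_i^{k_i}$ on $\cmod_{h,m}$ for exponents
of mixed sign and of size up to $d^2$, and we need to keep track of the
symmetric group. We prove a bound of the form
$c_h\, m!\, C^{m+\sum\sqrt{|k_i|}}$. Forgetting the marked points one at a time
would destroy the symmetry, so we forget them in batches, in order of
increasing $|k_i|$. This produces an equivariant filtration whose pieces are
indexed by decorated forests. Up to isomorphism there are only exponentially
many of these.

\subsection{Relation to previous work}
\subsubsection*{Convergence of generating series}
Quantum $K$-theory is due to Givental \cite{givental wdvv} and Lee \cite{lee}.
The closest earlier result on its convergence is that of Iritani, Milanov and
Tonita \cite{imt}. They prove that the ordinary big quantum $K$-ring converges
if $K(X)$ is generated by line bundles and the small $q$-shift operators
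converge. This is a genus $0$ statement about Euler characteristics, and it is
proved by reconstruction.

For cohomological invariants, Coates and Iritani \cite{coates iritani} deduce
convergence in higher genus from convergence in genus $0$ and semisimplicity.
Milanov \cite{milanov} in genus $0$, and Iritani \cite{iritani} in each genus,
treat varieties with a torus action having isolated fixed points and isolated
one-dimensional orbits. Iritani estimates the contribution of each localization
graph and then counts the graphs, and section \ref{sec projective} follows the
same plan. For an arbitrary smooth projective target, McLean \cite{mclean}
gives a genus $0$ bound which is factorial in the degree.

\subsubsection*{Cotangent line bundles}
In genus $0$ and for non-negative exponents, Pandharipande \cite{pandharipande}
showed that $\bigotimes L_i^{k_i}$ has no higher cohomology, and Lee
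\cite{lee formula} found a closed formula for its Euler characteristic. Our
lemma \ref{lemma forget} is a filtered form, for many points at once, of the
$K$-theoretic string equation of \cite{lee}. Permutation-equivariant string
equations in $K$-theory appear in \cite{givental7, string}. The intermediate
stacks we use are Hassett's \cite{hassett}. The behaviour of cotangent classes
under a change of weights was worked out by Alexeev and Guy
\cite{alexeev guy}.

\subsubsection*{Resolutions and Morse inequalities}
Resolutions by free algebras go back to Tate \cite{tate}. The idea of bounding
each cohomology group by data on a fixed locus is Witten's; see Wu and Zhang
\cite{wu zhang}, and Teleman \cite{teleman} for the method of local cohomology.
We use Halpern-Leistner's extension to derived stacks \cite{hl1,hl2}.

\subsection{Plan of the paper}
Section \ref{sec reps} introduces a measure of the size of a representation.
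In section \ref{sec push} we filter the push forwards of tautological complexes
under three kinds of maps between stacks of weighted curves. Section
\ref{sec forests} composes these maps, counts the pieces, and proves the
estimate for stable curves. Section \ref{sec projective} treats maps to
projective space. In section \ref{sec X} we resolve the structure sheaf of the
stack of maps to $X$. The main theorem and the convergence statement are proved
in section \ref{sec main}, and section \ref{sec examples} contains some small
examples.

\subsection{Future work}
Three questions are not addressed here. We give no estimate for $c_g$ as
$g\to\infty$. Our insertions are algebraic, so we say nothing about topological
$K$-theory classes outside the span of algebraic bundles. Finally, in
\cite{givental9} Givental considers a larger generating series, with an
independent input for each cycle length. Its convergence on a polydisc would
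need a finer bound on traces than (\ref{intro bound}) provides.

\subsection{Notation}
The ground field is $\C$. Stacks of stable maps carry their derived structure
\cite{stv}, and tensor products, pull backs and symmetric powers are derived.
For smooth $X$ the structure sheaf represents Lee's virtual structure sheaf;
see \cite[\S 6]{khan}. We write $H^\ast$ for the direct sum of all cohomology
groups, and $|k|=\sum|k_i|$ for a vector of integers.

The letters $c,C$ denote positive constants which may change from line to line.
They may depend on the target, the finite set of insertions and $\varepsilon$.
A constant which also depends on a genus has that genus as a subscript. The
following symbols recur.

\medskip
\begin{tabular}{p{1in} p{3.5in}}
$\norm V_G$ & The least dimension of a free $\C[G]$-module containing $V$.\\
$H,\ P,\ Z$ & Sets of heavy, light and free points.\\
$K_k$ & The complex $R\pi_\ast\omega_H^k$ carried by a free point.\\
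$\sigma(k)$ & The size $\sum_i (1+\lceil\sqrt{|k_i|}\rceil)$ of a vector $k$.\\
$\Fl_{h,m}$ & The bundle of complete flags in the Hodge bundle on
 $\cmod_{h,m}$.\\
$\lambda^u$ & For $u\in\Z^h$, the corresponding monomial in the tautological
 line bundles of $\Fl_{h,m}$.
\end{tabular}

\section{Representations and filtrations}
\label{sec reps}
\subsection{The size of a representation}
Let $V$ be a finite-dimensional representation of a finite group $G$. Since
$\C[G]$ is semisimple, $\norm V_G/|G|$ is the least number of generators of
$V$. Thus $\norm V_G$ is subadditive, does not increase on passing to a
subquotient, and is unchanged if $V$ is twisted by a one-dimensional character.
We have $\dim V\le\norm V_G\le |G|\dim V$, and a one-dimensional character
occurs in $V$ at most $\norm V_G/|G|$ times.

\begin{lemma}
\label{lemma norm}
Let $G'\subset G$ be a subgroup and $N\subset G$ a normal subgroup.
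\begin{enumerate}
\item If $G$ permutes the summands of $V=\bigoplus_{a\in A}V_a$, with
stabilizers $G_a$, then
\begin{equation*}
 \norm V_G\le\sum_{a\in A}\norm{V_a}_{G_a}\le |G|\sum_{a\in A/G}\dim V_a .
\end{equation*}
\item $\norm V_G\le [G:G']\norm V_{G'}$.
\item $\norm{V^N}_{G/N}\le \norm V_G/|N|$.
\item If $N$ acts trivially on $V$, then
$\norm{V\otimes W}_G\le\norm V_{G/N}\norm W_N$ for every representation $W$ of
$G$.
\end{enumerate}
\end{lemma}
\begin{proof}
Induction takes free modules to free modules. This gives (1), and also (2),
because $V$ is a quotient of the module induced from its restriction. Part (3)
follows from $\C[G]^N=\C[G/N]$. For (4), observe that $\C[G/N]\otimes W$ is
induced from the restriction of $W$ to $N$.
\end{proof}

\subsection{Building complexes}
Suppose $G$ acts on a stack. We say that an equivariant complex $E$ is
\emph{built from} complexes $E_a$, indexed by a finite $G$-set, if $E$ has a
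finite equivariant filtration whose associated graded is the direct sum of
shifts of the $E_a$, with $G$ permuting the summands. Filtrations are taken in
the stable $\infty$-category of complexes. We call the $E_a$ the \emph{pieces}.
Shifts, and twists by characters of $G_a$, affect none of our estimates and are
left out of the notation.

If $E$ is built from the $E_a$, then $H^\ast(E)$ is isomorphic to a subquotient
of $\bigoplus H^\ast(E_a)$. The relation is transitive. It is compatible with
pull back, push forward and tensor products, including products whose factors
are permuted by $G$. If $E$ is built from line bundles, then $\Sym^pE$ is built
from monomials of degree $p$ in them, each occurring at most once.

\begin{lemma}
\label{lemma beilinson}
Let $\ell_1,\dots,\ell_t$ be line bundles on a projective scheme. There are a
number $b$ and a finite set of line bundles such that every
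$\bigotimes\ell_i^{a_i}$ is built from at most $b(1+|a|)^b$ members of the set,
repetitions being allowed. In particular $\dim H^\ast(\bigotimes\ell_i^{a_i})$
grows at most polynomially in $|a|$.
\end{lemma}
\begin{proof}
Write each $\ell_i$ as a quotient of very ample bundles. It is then enough to
treat $\Oo(a)$ on a projective space $\PP^s$. By Beilinson's resolution of the
diagonal \cite{beilinson}, $\Oo(a)$ is built from the bundles $\Oo(-i)$ with
$0\le i\le s$, where $\Oo(-i)$ occurs $\dim H^\ast(\Omega^i(i+a))$ times.
\end{proof}

\section{Push forwards of tautological complexes}
\label{sec push}
\subsection{Weighted curves}
Fix a genus $h$ and a finite set $H$ with $2h-2+|H|>0$. Let $P$ be another
finite set, whose elements have multiplicities $\mu_j\in\Z_{>0}$. For a
positive integer $\nu\ge\max\mu_j$, let $M(H,P,\nu)$ be Hassett's stack
\cite{hassett} of stable weighted curves of genus $h$, with weight $1$ at the
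points of $H$ and weight $\mu_j/\nu$ at $j\in P$. Marked points lie in the
smooth locus, and a set of them may coincide when its total weight is at most
$1$. The stack is smooth and proper. For $\nu=1$ it is $\cmod_{h,H\sqcup P}$.

Let $\pi$ be the universal curve, with sections $s_i$, and put
\begin{equation*}
 L_i=s_i^\ast\omega_\pi,\qquad
 \omega_H=\omega_\pi\Big(\sum_{i\in H}s_i\Big),\qquad
 K_k=R\pi_\ast\omega_H^k .
\end{equation*}
A \emph{standard complex} is one of the form
\begin{equation*}
 V\otimes\bigotimes_{i\in H\sqcup P}L_i^{k_i}\otimes\bigotimes_{j\in Z}K_{k_j},
\end{equation*}
where $V$ is a finite-dimensional vector space and $Z$ is a third finite set.
We call the elements of $H$, $P$ and $Z$ \emph{heavy}, \emph{light} and
\emph{free} points, and the integers $k_i$ their \emph{exponents}.

The filtrations in the next three lemmas are natural under relabelling of the
points. In particular they are equivariant.

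\subsection{Releasing heavy points}
Let $O\subset H$, with $(h,H\setminus O)$ stable. We may view $\cmod_{h,H}$ as
$M(H\setminus O,O,1)$, so that the points of $O$ become light, of multiplicity
one. This changes the meaning of $K_k$.

\begin{lemma}
\label{lemma release}
The complex $R\pi_\ast\omega_H^k$ is built from
$R\pi_\ast\omega_{H\setminus O}^k$ and line bundles $L_i^b$, with $i\in O$ and
$|b|\le|k|$. Each pair $(i,b)$ occurs at most once.
\end{lemma}
\begin{proof}
Filter by the order of pole along $\sum_{i\in O}s_i$. The restriction of
$\omega_{H\setminus O}^k(ts_i)$ to $s_i$ is $L_i^{k-t}$, and $t$ lies between
$0$ and $k$.
\end{proof}

In a piece of a standard complex, each free point therefore either stays free,
or is \emph{absorbed} by some $i\in O$ and adds $b$ to the exponent of $i$.

\subsection{Merging light points}
Let $\nu\ge2$, suppose that all $\mu_j<\nu$, and consider the reduction map
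\begin{equation*}
 \rho:M(H,P,\nu-1)\to M(H,P,\nu).
\end{equation*}
Call $S\subset P$ \emph{critical} if its total multiplicity is $\nu$, and put
$k_S=\sum_{i\in S}k_i$. For a collection $\mc S$ of disjoint critical sets, the
locus where the points of each $S\in\mc S$ coincide is $M(H,P/\mc S,\nu)$. Here
each $S$ has been replaced by a single light point of multiplicity $\nu$.

\begin{lemma}
\label{lemma merge}
The push forward of a standard complex by $\rho$ is built from standard
complexes on the substacks $M(H,P/\mc S,\nu)$. There is at most one piece for
each choice of the following data.
\begin{itemize}
\item A collection $\mc S$ of disjoint critical sets, and disjoint subsets
$A_S\subset Z$ for $S\in\mc S$.
\item For each $j\in A_S$, integers $a_j,b_j$ with $|a_j|+|b_j|\le|k_j|$.
\item For each $S\in\mc S$, an integer $a_S$ between $0$ and $k_S$, an integer
$q_S$ between $0$ and $|A_S|$, and an element $\delta_S\in\{0,1\}$.
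\end{itemize}
In this piece the free points of $A_S$ are removed, the new point $S$ has
exponent
\begin{equation*}
 k'_S=k_S-a_S+q_S+\sum_{j\in A_S}b_j ,
\end{equation*}
and all other exponents are unchanged. For each $S$, the space $V$ is tensored
with a space of dimension at most
\begin{equation*}
 2^{|A_S|}\binom{e_S+|S|-2}{|S|-2},\qquad\text{where}\quad
 e_S=|a_S|+q_S+\sum_{j\in A_S}|a_j| .
\end{equation*}
\end{lemma}
\begin{proof}
We recall the structure of $\rho$ from \cite[\S 4]{hassett} and
\cite{alexeev guy}. Let $\Delta_S$ be the locus where the points of a critical
set $S$ coincide, and $L$ their common cotangent line. The normal bundle of
$\Delta_S$ is $L^{-1}\otimes(\C^S/\C)$. Loci belonging to distinct overlapping
sets are disjoint, and loci belonging to disjoint sets are transverse. The map
$\rho$ blows up all the $\Delta_S$. Let $E_S$ be the exceptional divisors. The
new universal curve is obtained from the pull back of the old one by blowing
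up, for each $S$, the common section of $S$ over $E_S$. These centres are
smooth, disjoint, and of codimension two. Call this second blow-up $\beta$, and
its exceptional divisors $T_S$.

Let $\xi$ be the pull back to $E_S$ of $\Oo(-1)$ on the projective space of
lines in $\C^S/\C$. Then $\Oo(E_S)|_{E_S}=\xi L^{-1}$, and for $i\in P$ the
cotangent line upstairs is $\rho^\ast L_i(\sum_{S\ni i}E_S)$. So
\begin{equation*}
 \bigotimes L_i^{k_i}=\rho^\ast\Big(\bigotimes L_i^{k_i}\Big)\otimes
 \bigotimes_S\Oo(k_SE_S).
\end{equation*}
The factor $\Oo(k_SE_S)$ is built from $\Oo$ and from sheaves
$(\xi L^{-1})^{a_S}$ on $E_S$, with $a_S$ between $0$ and $k_S$. We record the
first case as $\delta_S=a_S=0$, and the others as $\delta_S=1$.

Next consider $K_k$. Upstairs, $\omega_H^k$ is the pull back of $\omega_H^k$
twisted by $k\sum T_S$. It is built from this pull back and its tensor products
with the sheaves $\Oo_{T_S}(tT_S)$, for $t$ between $0$ and $k$. If $N$ is the
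normal bundle of the centre, then $R\beta_\ast\Oo_{T_S}(tT_S)$ is
$\Sym^{-t}N^\vee$ for $t\le0$, zero for $t=1$, and a shift of
$\Sym^{t-2}N\otimes\det N$ for $t\ge2$. Now $N^\vee$ is an extension of $L$ by
$\xi^{-1}L$, and $\omega_H$ restricts to $L$ on the centre. Hence $K_k$ is built
from $\rho^\ast K_k$ and sheaves $\xi^aL^{b}$ on the $E_S$, where $b=k-t$ and
$a$ lies between $0$ and $t$. Each occurs at most once, and $|a|+|b|\le|k|$.

Take the tensor product of all these filtrations. In a given piece, let $\mc S$
consist of those $S$ for which some factor is supported on $E_S$, and let $A_S$
be the set of free points contributing such a factor. The piece vanishes unless
the members of $\mc S$ are disjoint. The cohomology sheaves of the $p$-th
tensor power of $\Oo_{E_S}$ are
$\bigwedge^q\C^{p-1}\otimes(\xi^{-1}L)^q$, and here $p=|A_S|+\delta_S$.
Filtering by them introduces the index $q_S$, and a vector space of dimension
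at most $2^{|A_S|}$.

We now have a complex on $\bigcap_{S\in\mc S}E_S$ which is pulled back from
$M(H,P/\mc S,\nu)$, apart from one power of $\xi$ for each $S$. The exponent of
$\xi$ has absolute value at most $e_S$, and that of $L$ is $k_S'$. The
remaining transverse blow-ups have no effect on the push forward. Pushing
forward therefore replaces each power of $\xi$ by its cohomology on
$\PP^{|S|-2}$.
\end{proof}

We say that $S$ absorbs the points of $A_S$. The formulae give the inequality
\begin{equation}
\label{eq budget}
 |k'_S|+e_S\le\sum_{i\in S\cup A_S}|k_i|+2|A_S| .
\end{equation}

\subsection{Forgetting light points}
\begin{lemma}
\label{lemma forget}
Suppose $\nu\ge\sum_{j\in P}\mu_j$. The push forward of a standard complex by
$M(H,P,\nu)\to\cmod_{h,H}$ is built from standard complexes with the same $V$.
There is at most one piece for each choice of disjoint sets $A_i\subset P$, for
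$i\in H$, and of integers $p_j\ge0$, for $j\in A_i$, such that
\begin{equation*}
 \sum_{j\in A_i}p_j\le|k_i| .
\end{equation*}
In this piece the points of $A_i$ are removed, and the exponent of $i$ moves
towards zero by $\sum_{j\in A_i}p_j$. The other light points become free and
keep their exponents.
\end{lemma}
\begin{proof}
Let $\mc C$ be the universal curve over $\cmod_{h,H}$, and let
$\phi:M(H,P,\nu)\to\mc C^P$ be the map to its fibre power. The light points
have total weight at most one, so $\omega_H$ has degree zero on every component
contracted when they are forgotten. Thus $\omega_H$ and $K_k$ are pulled back,
and for $j\in P$ the bundle $L_j$ is the pull back of $\omega_H$ from the
$j$-th factor.

\'Etale locally, $\phi$ is a product of proper birational toric maps, one for
each node and each heavy point. In particular $R\phi_\ast\Oo=\Oo$. At a heavy
point $i$, choose a coordinate vanishing on $s_i$, and let $x_j$ be its values
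at the nearby light points. The corresponding toric map is given by the
barycentric subdivision of the orthant. Upstairs, the $x_j$ are locally totally
ordered by divisibility.

Let $\Delta_{ij}\subset\mc C^P$ be the divisor $x_j=0$, and $D_{ij}$ its pull
back. Put $D_i=\max_jD_{ij}$, and $D_{iA}=\min_{j\in A}D_{ij}$ for non-empty
$A\subset P$. The cotangent line at $i$ upstairs is $\phi^\ast L_i(D_i)$. By
the local product structure,
\begin{equation*}
 R\phi_\ast\bigotimes_{i\in H}\Oo(k_iD_i)
 =\bigotimes_{i\in H}R\phi_\ast\Oo(k_iD_i).
\end{equation*}
We filter each factor, using the fact that a globally generated line bundle on
a toric modification of affine space has no higher cohomology.

For $k\ge0$, the bundle $\Oo(kD_i)$ is generated by the $x_j^{-k}$. Its sections
are spanned by the monomials whose orders of pole in the $x_j$ add up to at
most $k$. Filter by this total order. The pieces are the restrictions of
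$\Oo(\sum p_j\Delta_{ij})$ to $\bigcap_{p_j>0}\Delta_{ij}$, for $p_j\ge 0$ with
$\sum p_j\le k$. Such a restriction is $L_i^{-\sum p_j}$.

For $k=-b<0$, the sequence
\begin{equation*}
 0\to\Oo(-bD_i)\to\Oo\to\bigoplus_{|A|=1}\Oo_{bD_{iA}}\to
 \bigoplus_{|A|=2}\Oo_{bD_{iA}}\to\cdots
\end{equation*}
is exact, because the ideals of the $bD_{ij}$ are locally totally ordered. Let
$I_A$ be the ideal of $\bigcap_{j\in A}\Delta_{ij}$. The bundle $\Oo(-bD_{iA})$
is generated by $I_A^b$, and this is its space of sections. Hence
$R\phi_\ast\Oo_{bD_{iA}}=\Oo/I_A^b$. The $I_A$-adic filtration has one piece
$L_i^{\sum p_j}$ on $\bigcap_{j\in A}\Delta_{ij}$ for each monomial
$\prod_{j\in A} x_j^{p_j}$ of degree less than $b$.

Tensor these filtrations over $i$. The supports meet only if the sets $A_i$ are
disjoint, and then they are transverse. For $j\in A_i$ the factor
$\omega_H^{k_j}$ is trivial along $s_i$. For any other $j\in P$ it pushes
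forward to $K_{k_j}$.
\end{proof}

Again we say that $i$ absorbs the points of $A_i$.

\section{Forests}
\label{sec forests}
\subsection{The forest of a piece}
Let $(h,m)$ be stable and $k\in\Z^m$. Choose a set $R$ of $\min(m,3)$ markings,
so that $(h,R)$ is stable. For $s\ge0$ let $O_s$ be the set of markings outside
$R$ whose initial exponent satisfies $|k_i|=s$.

Start with $\bigotimes L_i^{k_i}$ on $\cmod_{h,m}$, all points being heavy. For
each non-empty $O_s$, in order of increasing $s$, carry out the following
\emph{stage}.
\begin{enumerate}
\item Release $O_s$, by lemma \ref{lemma release}.
\item Apply lemma \ref{lemma merge} for $\nu=2,\dots,|O_s|$ in turn.
\item Forget the light points, by lemma \ref{lemma forget}.
\end{enumerate}
At the end, the push forward of $\bigotimes L_i^{k_i}$ to $\cmod_{h,R}$ has been
built from standard complexes without light points.

To each piece we attach a rooted forest. Its vertices are the $m$ markings and
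the points created by merging. An edge runs from each absorbed point to the
point absorbing it, and from each member of a merged set $S$ to the new point
$S$. The roots are the elements of $R$ and the free points left at the end.

We decorate the markings with their initial exponents and with whether they lie
in $R$. We decorate each edge with the operation which produced it. We also
record all the integers which index pieces in the three lemmas. The stage and
the value of $\nu$ for each merger can be read from the forest, so distinct
pieces have distinct decorated forests. The \emph{weight} of a forest is the
product, over its merged points, of the dimension bounds in lemma
\ref{lemma merge}. It is at least $\dim V$.

\subsection{Counting trees}
The \emph{size} of a tree or forest is $\sum(1+\lceil\sqrt{|k_i|}\rceil)$, summed
over its markings, with their initial exponents. Isomorphisms of forests
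preserve decorations but need not preserve the numbering of the markings.

\begin{lemma}
\label{lemma trees}
There is an absolute constant $C_1$ such that the isomorphism classes of
decorated trees of size $\sigma$ which arise in this way, for all $h,m,k$
together, have total weight at most $C_1^\sigma$. The root of such a tree has
final exponent at most $3\sigma^2$ in absolute value.
\end{lemma}
\begin{proof}
Suppose the tree has $n$ markings. It has fewer than $2n$ vertices, since
merged sets have at least two elements. At most $n$ of its vertices are ever
free, since each was formed by merging its own non-empty set of markings.

Embed the tree in the plane so that, at each marking, the integers $p_j$ of
lemma \ref{lemma forget} appear in decreasing order. There are at most $C^n$
plane rooted trees with the types of all edges and vertices specified. There
are at most $8^\sigma$ sequences of initial exponents of size $\sigma$. While a
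marking $i$ is heavy, its exponent only moves towards zero. So the $p_j$ at $i$,
over all stages, form a partition of an integer at most $|k_i|$. The usual
bound on the partition function leaves at most $C^{1+\sqrt{|k_i|}}$
possibilities. The factors $2^{|A_S|}$ in the weight have product at most
$2^n$. So far the total is at most $C^\sigma$.

Let $n_s$ of the markings lie in $O_s$. Each marking released by stage $s$ had
exponent of absolute value at most $s$ when released. By (\ref{eq budget}) and
lemmas \ref{lemma release} and \ref{lemma forget}, throughout stage $s$ we have
\begin{equation}
\label{eq stage budget}
 \sum_{\text{light or free }j}|k_j|+\sum_{\text{mergers so far}}e_S\le n(s+2).
\end{equation}
Here the $k_j$ are the current exponents, and both sums are taken within the
tree. The same argument bounds the final exponent of the root by
$2n+\sum|k_i|\le3\sigma^2$, where the sum is of initial exponents.

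We encode the remaining choices as one list of integers for each stage $s$. For
each merger $S$ in this stage we list $\delta_S,a_S,q_S$. We also list $|S|-1$
non-negative integers with sum $e_S$; the number of ways of doing so is the
binomial coefficient in the weight. For each point which becomes free at the
end of this stage, we list the one or two integers chosen when it is later
absorbed, if it ever is.

Since $\sum(|S|-1)\le n_s$, the list has length at most $6n_s$. By
(\ref{eq stage budget}), the absolute values of its entries add up to at most
$4n(s+2)$. The number of integer vectors of length $l$ whose absolute values
add up to at most $B$ is at most $2^l\binom{B+l}{l}$. So the number of lists is
at most
\begin{equation*}
 \left(\frac{Cn(s+2)}{n_s}\right)^{6n_s}.
\end{equation*}
Apply $\log y\le y$ with $y=n/(n_s(s+2)^2)$. This gives
\begin{equation*}
 \sum_{s:\,n_s>0} n_s\log\frac{n(s+2)}{n_s}\le
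 \sum_s\frac{n}{(s+2)^2}+3\sum_sn_s\log(s+2)\le C\sigma ,
\end{equation*}
which finishes the count.
\end{proof}

\subsection{The estimate for stable curves}
\begin{theorem}
\label{theorem curves}
There are an absolute constant $C_0\ge1$ and constants $c_h$ with the following
property. For all stable $(h,m)$, all $k\in\Z^m$ and $u\in\Z^h$, and every
$G\subset S_m$ preserving $k$,
\begin{equation*}
 \norm{H^\ast\Big(\Fl_{h,m},\ \lambda^u\otimes\bigotimes_iL_i^{k_i}\Big)}_G
 \le m!\;c_h(1+|u|)^{c_h}\,C_0^{\sigma(k)} .
\end{equation*}
\end{theorem}
\begin{proof}
The pointwise stabilizer of $R$ has index at most $8^m$ in $G$. By lemma
\ref{lemma norm}(2) we may assume that $G$ fixes $R$. The Hodge bundle is pulled
back from $\cmod_{h,R}$. So we can compute on $\Fl_{h,R}$, using the pieces
constructed above.

Choose a smooth projective variety $B$ with a generically finite surjection to
$\Fl_{h,R}$. By the trace map, the cohomology of a complex on $\Fl_{h,R}$ is a
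natural direct summand of that of its pull back to $B$. This remains true if
$B$ is replaced by a flag bundle over it.

Apply lemma \ref{lemma beilinson} to $\omega_R$ on the universal curve over $B$,
and push forward. We find that all the $K_k$ are built from a fixed finite set
of perfect complexes on $B$. Represent these by complexes of vector bundles,
and pass to a product of flag bundles. Then every $K_k$ is built from at most
$c_h(1+|k|)^{c_h}$ members of a fixed finite set of line bundles. The variety
$B$ depends only on $h$ and $|R|$.

Add to each free root the choice of one of these line bundle pieces. Each
forest now indexes the product of a vector space $V$ and a line bundle on $B$.
After tensoring with $\lambda^u$, this line bundle is a monomial of degree at
most $|u|+|k|+m$ in a fixed finite set. By lemma \ref{lemma beilinson}, its
cohomology has dimension at most $c_h(1+|u|)^{c_h}2^{\sigma(k)}$.

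The numbered forests in a given isomorphism class lie in one $S_m$-orbit, and
so in at most $m!/|G|$ orbits of $G$. By lemma \ref{lemma norm}(1), it remains
to bound the total weight of the isomorphism classes of forests of size
$\sigma=\sigma(k)$. A forest is a multiset of trees, so this total is at most
the coefficient of $x^\sigma$ in
\begin{equation*}
 \prod_\tau\left(1-\operatorname{weight}(\tau)\,
 x^{\operatorname{size}(\tau)}\right)^{-1}.
\end{equation*}
Here $\tau$ runs over isomorphism classes of trees, including the new choice at
the root. Put $x=1/(2C_1)$. By lemma \ref{lemma trees}, each term
$\operatorname{weight}(\tau)x^{\operatorname{size}(\tau)}$ is at most $1/2$, and
their sum is at most $\sum_{t\ge1}c_h(1+3t^2)^{c_h}2^{-t}$. Thus the product
converges to a number depending only on $h$, and the coefficient is at most
$c_h(2C_1)^\sigma$.
\end{proof}

\section{Stable maps to projective space}
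\label{sec projective}
Write $\mc M=\cmod_{g,n}(\PP^r,d)$, with universal curve $\pi$ and universal map
$f$. Let $V_l$, for $l\ge2$, be vector spaces with $\dim V_l\le(r+1)^l$. Define
perfect complexes $T_j$ on $\mc M$ by
\begin{equation}
\label{eq T}
 \bigoplus_{j\ge0}T_j=\Sym\Big(\bigoplus_{l\ge2}V_l\otimes
 (R\pi_\ast f^\ast\Oo(l))^\vee[l-1]\Big),
\end{equation}
where the summand indexed by $l$ has degree $l-1$ in the grading by $j$. The
cohomology sheaves of $T_j$ lie in degrees at most $-j$. In this section we
estimate the cohomology of the complexes
\begin{equation*}
 F=T_j\otimes\bigotimes_{i=1}^nL_i^{k_i}\otimes\ev_i^\ast\Oo(t_i).
\end{equation*}
They are equivariant for the diagonal torus, which acts trivially on the $V_l$.

\subsection{A Morse inequality}
We use the following result of Halpern-Leistner. The filtration is the one
constructed in the proof of \cite[Theorem 5.1]{hl1}; see also \cite{hl2}. Let
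$\mc X$ be a quasi-smooth derived quotient stack, and $\mc S$ a closed
$\Theta$-stratum with centre $\mc Z$. Split the restriction of the cotangent
complex to $\mc Z$ by weight, as
$\mathbb L^-\oplus\mathbb L_{\mc Z}\oplus\mathbb L^+$. For a perfect complex $E$,
the local cohomology $R\Gamma_{\mc S}(\mc X,E)$ has an exhaustive, bounded below
filtration, whose associated graded is a shift of
$R\Gamma(\mc Z,E\otimes\mc N)$, where
\begin{equation*}
 \mc N=\Sym\left(\mathbb L^-\oplus(\mathbb L^+)^\vee\right)\otimes
 \det(\mathbb L^+)^\vee .
\end{equation*}

\begin{lemma}
\label{lemma morse}
Let $\Gm$ act on $\mc M$ through the diagonal torus, and let $G\subset S_n$
preserve the pairs $(k_i,t_i)$. Replace $\Gm$ by a suitable finite cover. Then
for every weight $w$, the $G$-module $H^\ast(\mc M,F)_w$ is isomorphic to a
subquotient of $H^\ast(\mc M^{\Gm},F\otimes\mc N)_w$.
\end{lemma}
\begin{proof}
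The stack $\mc M$ is a proper quasi-smooth Deligne-Mumford quotient stack, and
its coarse space has an equivariant ample line bundle. Its
Bia{\l}ynicki-Birula decomposition \cite[\S 5]{ahr}, ordered by the weights of
that line bundle, is a $\Theta$-stratification of $[\mc M/(G\times\Gm)]$. The
centres are given by the fixed locus. Apply the result above to each stratum,
with $E$ the product of $F$ and an irreducible representation of $G\times\Gm$.
The long exact sequences of local cohomology give the required inequality for
the multiplicity of each irreducible representation.
\end{proof}

\subsection{Fixed loci}
We recall their description from \cite{kontsevich, graber pandharipande}. The
components of the fixed locus of the torus are indexed by connected graphs
$\Gamma$ with $n$ numbered legs. Each vertex $v$ carries a genus $g_v$ and a
coordinate point of $\PP^r$. Each edge $e$ carries a degree $d_e\ge1$, and
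$\sum d_e=d$. Let $m_v$ be the number of half-edges at $v$, including legs. The
component is the quotient of
\begin{equation*}
 M_\Gamma=\prod_{v\text{ stable}}\cmod_{g_v,m_v}
\end{equation*}
by $(\prod_e\Z/d_e)\rtimes\Aut\Gamma$. The obstruction space has no part of
weight zero, so the derived fixed locus is this smooth stack.

\begin{lemma}
\label{lemma graphs}
$\displaystyle\sum_\Gamma\frac{\prod_vm_v!}{|\Aut\Gamma|}\le c_g\,n!\,C^{d+n}$.
\end{lemma}
\begin{proof}
The left side counts graphs with an ordering of the half-edges at each vertex.
Cutting at most $g$ edges gives a plane tree with at most $d+n+g$ edges and
legs. There are at most $C^{d+n+g+1}$ such trees with the type of each end
specified. The cut ends can be paired in at most $(2g)!$ ways, and the legs
numbered in $n!$ ways. The choices of a first half-edge at each vertex, of the
coordinate points, of the $d_e$ and of the $g_v$ contribute another
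$C^{d+n+g+1}$.
\end{proof}

Let $\Fl_\Gamma$ be the product of the $\Fl_{g_v,m_v}$ over the stable vertices.
Pulling back from $M_\Gamma$ to $\Fl_\Gamma$ does not change cohomology. Let
$A_\Gamma$ be the group of automorphisms of $\Gamma$ which are allowed to permute
the legs by an element of $G$. It acts on $\Fl_\Gamma$, and is an extension by
$\Aut\Gamma$ of the stabilizer of $\Gamma$ in $G$.

\begin{lemma}
\label{lemma product}
Let $\ell$ be a line bundle on $\Fl_\Gamma$ which is a product of bundles of the
kind in theorem \ref{theorem curves}, with exponents $u_v,k_v$. Suppose that
$\ell$ is equivariant for a subgroup $A\subset A_\Gamma$ preserving these
exponents. Then
\begin{equation*}
 \norm{H^\ast(\Fl_\Gamma,\ell)}_A\le(d+1)\prod_vm_v!
 \prod_{v\text{ stable}}c_{g_v}(1+|u_v|)^{c_{g_v}}C_0^{\sigma(k_v)} .
\end{equation*}
\end{lemma}
\begin{proof}
Up to a character of $A$, the cohomology is the tensor product of the
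cohomology groups at the vertices, with a factor $\C$ at an unstable vertex.
Order the vertices so that each after the first is adjacent to an earlier one.
Pass to the stabilizer $A_0$ of the first vertex, which has index at most
$d+1$. Let $A_t\subset A_0$ fix all half-edges at the first $t$ vertices. Then
$A_t$ fixes the next vertex, and acts on its factor through the permutation
group $A_t/A_{t+1}$. Apply lemma \ref{lemma norm}(4) and theorem
\ref{theorem curves} at each vertex in turn.
\end{proof}

\subsection{Weights}
Fix $0<\varepsilon\le1$. Put $\eta=\varepsilon/12$ and
$\alpha_i=\eta\,2^{-i/(r+1)}$, for $0\le i\le r$. These numbers are linearly
independent over $\mathbb Q$, and Liouville's inequality gives
\begin{equation}
\label{eq liouville}
 \Big|\sum a_i\alpha_i\Big|\ge c\,|a|^{-r}\qquad\text{for }0\ne a\in\Z^{r+1}.
\end{equation}
For given $g,n,d$ and $F$, only finitely many characters occur in the lists
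below. Choose a one-parameter subgroup with the same fixed locus as the torus,
and with weights nearly proportional to $\alpha$. After rescaling, we may assume
that the weight of each of these characters is within a factor of two of its
value at $\alpha$. We describe weights by their values at $\alpha$.

The normalization sequence of the universal curve builds
$R\pi_\ast f^\ast\Oo(l)$, on $\Fl_\Gamma$, from at most $(l+4)d+g+1$ line
bundles. An edge joining the coordinate points $i$ and $i'$ gives trivial lines
of weights $(a\alpha_i+a'\alpha_{i'})/d_e$, where $a,a'\ge0$ and $a+a'=ld_e$. A
stable vertex or a node over the point $i$ gives a trivial line of weight
$l\alpha_i$. A vertex of genus $g_v$ gives in addition the duals of its $g_v$
Hodge lines, with the same weight.

Combine this with the Euler sequence and with the deformations and
automorphisms of the curve. We find that $\mathbb L^-\oplus\mathbb L^+$ is built
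from line bundles which, up to duals and the signs of weights, are among the
following. Lines of weight zero are omitted.
\begin{enumerate}
\item[(a)] For each edge and each $0\le i''\le r$, trivial lines of weights
$(a\alpha_i+a'\alpha_{i'})/d_e-\alpha_{i''}$, where $a,a'\ge0$ and $a+a'=d_e$.
\item[(b)] At most $C(d+g+1)$ trivial lines and Hodge lines, of weights
$\alpha_i-\alpha_{i'}$.
\item[(c)] For each edge, at most two trivial lines of weight
$(\alpha_i-\alpha_{i'})/d_e$.
\item[(d)] For each node joining two edges, a trivial line of weight
$(\alpha_i-\alpha_{i'})/d_e+(\alpha_i-\alpha_{i''})/d_{e'}$.
\item[(e)] For each node joining an edge $e$ to a stable vertex, the cotangent
line of the vertex curve there, with weight $(\alpha_i-\alpha_{i'})/d_e$.
\end{enumerate}
Call these the \emph{normal lines}, and let $w_\ell>0$ be the absolute value of
the weight of $\ell$. All the filtrations are $A_\Gamma$-equivariant.

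\begin{lemma}
\label{lemma weights}
We have
\begin{equation*}
 \prod_{\ell\text{ of types (a)--(d)}}\ \sum_{b\ge0}e^{-bw_\ell}\ \cdot
 \prod_{\ell\text{ of type (e)}}\ \sum_{b\ge0}e^{-bw_\ell}C_0^{3+\sqrt b}
 \ \le\ C^{d+g+1}.
\end{equation*}
\end{lemma}
\begin{proof}
A factor of the first kind is at most $1+1/w_\ell$. For fixed $e$ and $i''$, the
weights in (a) form an arithmetic progression with difference at least $c/d_e$.
On each side of zero, the nearest non-zero term has absolute value at least
$cd_e^{-r-1}$, by (\ref{eq liouville}). The other terms contribute at most
$\prod_{a=1}^{d_e}(1+Cd_e/a)^2\le C^{d_e}$. The factors of type (b) are bounded,
and those of type (c) are at most $Cd_e$. By (\ref{eq liouville}), those of type
(d) are at most $C(d_ed_{e'})^{r+1}$, and each edge occurs in at most two of
them.

For type (e) we have $w_\ell\ge c/d_e$, and so
$\sqrt b\,\log C_0\le bw_\ell/2+Cd_e$. The factor is therefore at most
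$C^{d_e}$. Again each edge occurs at most twice.
\end{proof}

The last step is the reason for the square roots in theorem
\ref{theorem curves}.

\subsection{The estimate for projective space}
\begin{proposition}
\label{prop projective}
Put $N=d+n+j+|t|$. For every $G\subset S_n$ preserving the pairs $(k_i,t_i)$,
\begin{equation*}
 \norm{H^\ast(\mc M,F)}_G\le c_g\,n!\,C^N e^{\varepsilon|k|}.
\end{equation*}
\end{proposition}
\begin{proof}
On $\Fl_\Gamma$ the complex $F$ is built from line bundles. With $x=1/(2r+2)$,
their number is at most
\begin{equation}
\label{eq number}
 x^{-j}\prod_{l\ge2}(1-x^{l-1})^{-(r+1)^l((l+4)d+g+1)}\le C^{N+g+1}.
\end{equation}
Each is a product of at most $j$ Hodge lines, the $L_i^{k_i}$ at the legs of
stable vertices, and a character. Since $l\le2(l-1)$, its weight has absolute
value at most $CN+2\eta|k|$.

The complex $\mc N$ is built, in each weight, from monomials in the normal
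lines. Dualize the normal lines where necessary so that their weights are all
negative. Each monomial has the form $\prod\ell^{\,b_\ell-1}$ with $b_\ell\ge0$,
and occurs at most once; the shift by one allows for the determinant. Also
$\sum w_\ell\le C(d+g+1)$. Lemma \ref{lemma morse} shows that all weights of
$H^\ast(\mc M,F)$ are at most
\begin{equation*}
 W=C(N+g+1)+2\eta|k| .
\end{equation*}
The same lemma for the inverse action shows that they are at least $-W$. Hence
we only need the monomials with
\begin{equation}
\label{eq cutoff}
 \sum_\ell b_\ell w_\ell\le2W .
\end{equation}

Apply lemma \ref{lemma product} to the product of such a monomial and a piece
of $F$, with $A$ the stabilizer of the pair. The Hodge lines among the normal
lines have $w_\ell\ge c$, so $|u_v|\le C(N+g+1+|k|)$. There are at most $g$
vertices of positive genus. Therefore
\begin{equation*}
 (d+1)\prod_{v\text{ stable}}c_{g_v}(1+|u_v|)^{c_{g_v}}\le
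 c_g\,C^Ne^{\varepsilon|k|/3}.
\end{equation*}
In $\prod C_0^{\sigma(k_v)}$, the legs contribute at most
$C^ne^{\varepsilon|k|/3}$. A normal line of type (e) contributes at most
$C_0^{3+\sqrt{b_\ell}}$.

Now sum over the pieces of $F$ and over the monomials. Under
(\ref{eq cutoff}) we may insert the factor $e^{2W-\sum b_\ell w_\ell}\ge1$, and
then sum over all $b_\ell\ge0$. By lemma \ref{lemma norm}(1), lemma
\ref{lemma weights} and (\ref{eq number}), the $A_\Gamma$-module $U_\Gamma$ formed
by the cohomology of all these line bundles satisfies
\begin{equation*}
 \norm{U_\Gamma}_{A_\Gamma}\le c_g\,C^Ne^{\varepsilon|k|}\prod_vm_v! .
\end{equation*}
Here we used $4\eta=\varepsilon/3$. In weights between $-W$ and $W$, the
contribution of $\Gamma$ to lemma \ref{lemma morse} is a subquotient of
$U_\Gamma^{\Aut\Gamma}$. Parts (1) and (3) of lemma \ref{lemma norm} give
\begin{equation*}
 \norm{H^\ast(\mc M,F)}_G\le\sum_\Gamma
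 \frac{\norm{U_\Gamma}_{A_\Gamma}}{|\Aut\Gamma|},
\end{equation*}
and lemma \ref{lemma graphs} completes the proof.
\end{proof}

\section{Stable maps to $X$}
\label{sec X}
\subsection{Koszul embeddings}
Let $X$ be a projective scheme with an ample line bundle. Every sufficiently
high Veronese subring of a standard graded algebra is Koszul \cite{backelin}.
After replacing the line bundle by a power, which only rescales $d$, we may
therefore assume that $X\subset\PP^r$ has a Koszul homogeneous coordinate ring
$A$, with $\dim A_1=r+1$. We need two consequences.

First, the Koszul dual $A^!$ is the enveloping algebra of a graded Lie
superalgebra $\mathfrak g$ generated by $A_1^\vee$, and the Chevalley-Eilenberg
algebra of $\mathfrak g$ resolves $A$ \cite{polishchuk positselski, avramov}.
That is, there is a quasi-isomorphism of commutative differential graded
algebras
\begin{equation}
\label{eq tate}
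 \Big(\Sym\bigoplus_{l\ge1}V_l[l-1],\ \partial\Big)\to A ,
\end{equation}
where $V_l=\mathfrak g_l^\vee$ has internal degree $l$. In particular $V_1=A_1$
and $\dim V_l\le(r+1)^l$. We use these spaces in (\ref{eq T}).

Second, we have a bound on resolutions of sheaves.
\begin{lemma}
\label{lemma sheaves}
Every coherent sheaf $E$ on $X$ has a left resolution whose $j$-th term is a sum
of at most $C^{j+1}$ bundles $\Oo_X(t)$, with $|t|\le j+C$.
\end{lemma}
\begin{proof}
Take the minimal free resolution of $M=\bigoplus_{t\ge0}H^0(E(t))$ over $A$. A
finitely generated module over a commutative Koszul algebra has finite
regularity \cite{avramov eisenbud}. So $\Tor^A_j(M,\C)_t$ vanishes unless
$j\le t\le j+C$. The Koszul resolution of $\C$ exhibits this group as a
subquotient of $M_{t-j}\otimes(A^!_j)^\vee$, and $\dim A_j^!\le(r+1)^j$.
\end{proof}

\subsection{The structure sheaf}
\begin{proposition}
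\label{prop resolution}
The map $\iota:\cmod_{g,n}(X,d)\to\mc M$ is affine. The algebra $\iota_\ast\Oo$
has an exhaustive increasing $S_n$-equivariant filtration, indexed by $j\ge0$,
whose graded pieces are the $T_j$.
\end{proposition}
\begin{proof}
Let $\mc C$ be the universal curve over $\mc M$. The derived stack
$\cmod_{g,n}(X,d)$ is the Weil restriction along $\pi$ of the affine morphism
$\mc C\times_{\PP^r}X\to\mc C$.

By Serre duality, the functor $\pi^\ast$ on complexes has the left adjoint
$\pi_+=R\pi_\ast(-\otimes\omega_\pi)[1]$. This commutes with base change and
preserves connectivity. It follows that $\pi^\ast$ on commutative algebras has a
left adjoint $\pi_\times$ with the same two properties, and that
\begin{equation*}
 \pi_\times\Sym(U)=\Sym(\pi_+U).
\end{equation*}
By adjunction, the Weil restriction of $\Spec\mc A$ is $\Spec\pi_\times\mc A$;
compare \cite[\S 19.1]{lurie}. Thus $\iota$ is affine and
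$\iota_\ast\Oo=\pi_\times f^\ast\Oo_X$.

Sheafify (\ref{eq tate}) on $\PP^r$, and filter it by the subcomplexes of
homological degree at most $j$. This makes $\Oo_X$ a filtered algebra, whose
associated graded is the free algebra on
$\bigoplus_{l\ge2}V_l\otimes\Oo(-l)[l-1]$. The functor $\pi_\times$ is defined in
the same way for algebras filtered or graded by $\Z_{\ge0}$. It commutes with
taking the associated graded and the underlying algebra, because the right
adjoints of these two functors commute with $\pi^\ast$. Since
$\pi_+f^\ast\Oo(-l)=(R\pi_\ast f^\ast\Oo(l))^\vee$, the associated graded of
$\iota_\ast\Oo$ is (\ref{eq T}). The construction does not involve the numbering
of the marked points, so it is equivariant.
\end{proof}

\section{From bounds on cohomology to convergence}
\label{sec main}
\subsection{Cohomology}
Fix a polarized complex projective scheme $X$, a finite set $\mc E$ of coherent
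sheaves on $X$, and $\varepsilon>0$. For $E_1,\dots,E_n\in\mc E$ and
$k\in\Z^n$, put
\begin{equation*}
 \mc H^q=H^q\Big(\cmod_{g,n}(X,d),\ \bigotimes_{i=1}^n
 L_i^{k_i}\otimes\ev_i^\ast E_i\Big).
\end{equation*}
The stack is the union over all curve classes of degree $d$.

\begin{theorem}[Main theorem]
\label{main theorem}
There are a constant $C$, independent of $g$, and constants $c_g$, with the
following property. For all $g,n,d,b\ge0$, all insertions $(E_i,k_i)$, and every
$G\subset S_n$ preserving the insertions,
\begin{equation*}
 \Big\|\bigoplus_{q\ge-b}\mc H^q\Big\|_G\le
 c_g\,n!\,C^{d+n+b}\,e^{\varepsilon|k|}.
\end{equation*}
If $X$ is smooth, then
\begin{equation*}
 \Big\|\bigoplus_{q\in\Z}\mc H^q\Big\|_G\le c_g\,n!\,C^{d+n}\,e^{\varepsilon|k|}.
\end{equation*}
\end{theorem}
\begin{proof}
We may assume $\varepsilon\le1$. For a stable map to $\PP^r$ we have
$h^0(f^\ast\Oo(1))\le d+1$, and so $h^0(f^\ast T\PP^r)\le(r+1)(d+1)+g$. The
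classical stack underlying $\mc M$ therefore has dimension at most
\begin{equation*}
 D=4g+n+(r+1)(d+1),
\end{equation*}
and sheaves on it have no cohomology above degree $D$.

Resolve each $E_i$ by lemma \ref{lemma sheaves}, and filter the resolution by
homological degree. Then apply proposition \ref{prop resolution} and the
projection formula. Both filtrations are equivariant, bounded below and
exhaustive, and cohomology commutes with filtered colimits. So $\mc H^q$ is
isomorphic to a subquotient of a sum of groups
\begin{equation*}
 H^{q+\sum j_i}\Big(\mc M,\ T_j\otimes\bigotimes_i
 L_i^{k_i}\otimes\ev_i^\ast\Oo(t_i)\Big).
\end{equation*}
There is one summand for each $j\ge0$ and each choice, for every $i$, of a
summand $\Oo_X(t_i)$ in some term $j_i$ of the resolution of $E_i$. The group $G$
permutes these choices.

Since $T_j$ lies in degrees at most $-j$, a summand with $q\ge-b$ vanishes unless
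$j+\sum j_i\le D+b$. By lemma \ref{lemma sheaves}, at most $C^{D+b}$ choices
satisfy this condition, and each has $d+n+j+|t|\le C(D+b)$. The first
inequality now follows from lemma \ref{lemma norm}(1) and proposition
\ref{prop projective}. The factor $C^g$ is absorbed into $c_g$.

Suppose that $X$ is smooth. Then $TX$ is a quotient of a sum of copies of
$\Oo(-a)$, for some $a\ge0$. By Riemann-Roch, $h^1(f^\ast\Oo(-a))\le ad+g$, so
$h^1(f^\ast TX)\le C(d+g)$ for every stable map. Locally, $\cmod_{g,n}(X,d)$ is
thus the derived zero locus of at most $C(d+g)$ functions on a smooth scheme.
Each $E_i$ has Tor-dimension at most $\dim X$. Hence $\mc H^q=0$ for
$q<-C(d+n+g)$, and the second inequality follows from the first.
\end{proof}

\subsection{Permutation-equivariant potentials}
Let $X$ be smooth. Givental's mixed descendent potential \cite{givental7} is
\begin{equation*}
 \mc F_g(\mathbf y,\mathbf t)=\sum_{\beta,m,n}\frac{Q^\beta}{m!}\,
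 \chi\Big(\cmod_{g,m+n}(X,\beta)/S_n,\ \bigotimes_{i\le m}\ev_i^\ast
 \mathbf y(L_i)\otimes\bigotimes_{i>m}\ev_i^\ast\mathbf t(L_i)\Big).
\end{equation*}
The purely permutation-equivariant potential is the case $\mathbf y=0$, and the
ordinary potential is the case $\mathbf t=0$. The coefficients of $\mathbf t$
lie in a $\lambda$-algebra, which we take to be generated by line elements
$x_a$. Thus
\begin{equation*}
 \mathbf t=\sum_a\pm x_aE_aq^{k_a},\qquad \mathbf y=\sum_ay_aE_aq^{k_a},
\end{equation*}
where $a$ runs over a countable set, $E_a\in\mc E$ and $k_a\in\Z$. The same pair
$(E_a,k_a)$ may occur for many $a$.

\begin{corollary}
For every $\varepsilon>0$ there is a $\delta>0$, independent of $g$, such that
all the series $\mc F_g$ converge absolutely and uniformly on the domain
\begin{equation*}
 \sum_a(|x_a|+|y_a|)\,e^{\varepsilon|k_a|}\le\delta,\qquad
 |Q^\beta|\le\delta^{\deg\beta}\quad\text{for effective }\beta .
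\end{equation*}
\end{corollary}
\begin{proof}
Consider the coefficient of $Q^\beta\prod x_a^{n_a}y_a^{m_a}$, with
$n=\sum n_a$ and $m=\sum m_a$, and put $G=\prod S_{n_a}$. Up to sign, this
coefficient is $1/\prod m_a!$ times the alternating sum of the multiplicities
of a one-dimensional character of $G$ in the corresponding cohomology groups.
The character is the sign on the factors where $\mathbf t$ has a minus sign, and
is trivial on the others. By theorem \ref{main theorem}, the absolute values of
these coefficients, summed over all $\beta$ of degree $d$, are at most
\begin{equation*}
 c_g\,\frac{(m+n)!}{\prod m_a!\,n_a!}\,C^{d+m+n}
 \prod_ae^{\varepsilon(m_a+n_a)|k_a|}.
\end{equation*}
By the multinomial theorem, $\mc F_g$ is majorized by
$c_g\sum_{d,p\ge0}(C\delta)^{d+p}$, where $p$ is the total number of marked
points. Take $\delta=1/(2C)$.
\end{proof}

Since $\varepsilon$ is arbitrary, the inputs may be Laurent series in $q$ which
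converge on any given neighbourhood of the unit circle.

\section{Examples}
\label{sec examples}
\subsection{The filtrations in genus zero}
Let $h=0$ and $R=\{1,2,3\}$. Then $\cmod_{0,R}$ is a point, and
$K_k=R\Gamma(\PP^1,\Oo(k))$ has Euler characteristic $k+1$.

\begin{example}
On $\cmod_{0,4}$ we have $\chi(L_1^a\otimes L_4^k)=a+k+1$.
\end{example}
Only lemma \ref{lemma forget} is needed. If the point $4$ becomes free, we get
$K_k$. If $a\ge0$, it may instead be absorbed by the point $1$, with
$p_4=1,\dots,a$. This gives $a$ lines in degree zero. If $a<0$, it may be
absorbed with $p_4=0,\dots,|a|-1$, which gives $|a|$ lines in degree one. The
total agrees with the fact that the bundle has degree $a+k$ on $\PP^1$.

\begin{example}
On $\cmod_{0,5}$ we have $\chi(L_4^k\otimes L_5^k)=3k^2+3k+1$ for $k\ge0$.
\end{example}
The only critical set is $S=\{4,5\}$. The piece in which the two points do not
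merge is $K_k\otimes K_k$. The pieces in which they do have $a_S=1,\dots,2k$, and
give $K_{2k-a_S}$. The total is $(k+1)^2+k(2k+1)$. This agrees with Riemann-Roch
on the quintic del Pezzo surface, where $\psi_4+\psi_5$ has self-intersection
$6$ and anticanonical degree $6$.

\subsection{The factorial}
\begin{example}
We have $\dim H^0(\cmod_{0,n},L_1\otimes\dots\otimes L_n)\ge(n-2)!$.
\end{example}
Forget the last point. For $i<n$ the pull back of $L_i$ injects into $L_i$. The
push forward of $L_n$ is trivial of rank $n-2$, by taking residues. The
inequality follows by induction. So the factor $n!$ in theorem
\ref{main theorem} is needed even when $X$ is a point. The theorem says that
this space is nevertheless generated by at most $C^n$ sections under the action
of $S_n$.

\end{document}
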